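\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\ii}{^{-1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Left-orderable simple groups of finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group is of type $F$ if it has a finite classifying space. We show that there are left-orderable simple groups of type $F$. In fact, there are infinitely many in each cohomological dimension $d\ge 2$, and every right-angled Artin group embeds in a left-orderable simple group of type $F$. The two-dimensional examples are generated by four free groups, each acting on the next by automorphisms. Their simplicity is proved by an elementary argument on a pair of locally infinite trees.
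\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{left-orderable} if it carries a total order invariant under left multiplication. For a countable group, this means that it acts faithfully on the line by increasing homeomorphisms. A group is \emph{of type $F$} if it has a finite classifying space.
Burger--Mozes \cite{BMlattices} constructed the first simple groups of type $F$, and Hyde--Lodha constructed the first finitely generated \cite{HL1} and the first finitely presented \cite{HL2} left-orderable simple groups.

It has remained open whether a simple group can have both properties. The groups of \cite{HL2} contain free abelian groups of every finite rank, and so have infinite cohomological dimension. For the Burger--Mozes groups, left-orderability is recorded as an open question in \cite{FLZ,HL2}. To our knowledge, no simple group of type $F$ has been shown to act non-trivially on the line, or even on the circle.

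This paper has two aims: (1) to construct left-orderable simple groups of type~$F$, and (2) to prove a general statement on normal subgroups that makes the construction possible.

\subsection*{Left-orderable simple groups of type $F$.}
Our main result settles the existence problem in every possible dimension.

\begin{theoremA}\label{thm:A}
For every $d\ge 2$, there are infinitely many pairwise non-isomorphic left-orderable simple groups that have cohomological dimension $d$ and a finite $d$-dimensional classifying space.
\end{theoremA}

The same construction gives an embedding theorem.

\begin{theoremA}\label{thm:B}
Every finitely generated right-angled Artin group embeds in a left-orderable simple group of type $F$.
\end{theoremA}

\begin{remark}
The Burger--Mozes groups have dimension two. A simple group of type $F$ and dimension three was recently found by Ji--Xie--Yang \cite{JXY}. Both constructions use commensurated free subgroups and normal subgroup theorems coming from ergodic theory. Our proof uses neither, and it does not decide whether those groups are left-orderable.
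\end{remark}

\subsection*{Normal subgroups for cycles of actions.}
A \emph{cycle of actions} consists of groups $G_i$ and homomorphisms $\rho_i\colon G_i\to\Aut(G_{i+1})$, indexed by $i\in\bbZ/4$. Its \emph{associated group} is
\begin{equation}\label{eq:Gamma}
\Gamma=\big\langle\, G_0,G_1,G_2,G_3 \;\big|\; ghg\ii=\rho_i(g)(h)\ \text{ for } g\in G_i,\ h\in G_{i+1}\,\big\rangle .
\end{equation}
This imitates the presentation of Higman's group \cite{Higman}, which is left-orderable by a theorem of Rivas--Triestino \cite{RT} but is not simple.

Write $L_i:=\rho_{i-1}(G_{i-1})\le\Aut(G_i)$. We call a non-trivial group \emph{strongly centerless} if each of its non-trivial subnormal subgroups has trivial centralizer. Non-abelian free groups are examples.

\begin{theoremA}\label{thm:C}
Suppose that a cycle of actions satisfies the following for all $i\in\bbZ/4$:
\begin{enumerate}[label=\textup{(S\arabic*)}]
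\item\label{S1} $G_i$ and $L_i$ are strongly centerless;
\item\label{S2} no non-trivial subnormal subgroup of $L_i$ fixes a non-trivial element of $G_i$;
\item\label{S3} for every $1\ne g\in G_i$ there is $\ell\in L_i$ such that $\rho_{i+1}\circ\rho_i(\ell(g))\neq\rho_{i+1}$ as homomorphisms on $G_{i+1}$;
\item\label{S4} neither $\rho_0$ nor $\rho_2$ is injective.
\end{enumerate}
Then every non-trivial normal subgroup of $\Gamma$ meets each $G_i$ non-trivially.
\end{theoremA}

\begin{remark}
The main step in the proof is an independence property of local actions along a geodesic in a Bass--Serre tree (Proposition~\ref{prop:independence}). For finite simple local groups, properties of this kind go back to Burger--Mozes \cite[\S3.3]{BMlocal}. The closest earlier argument is in \cite{JXY}, where independence of finite quotients at the two ends of a segment is used to show that an amalgam acts faithfully. Our local groups have to preserve orders, so they are infinite, and \ref{S1} takes the place of their simplicity.
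\end{remark}

Theorem~\ref{thm:B} suggests the following question.

\begin{question}
Does every left-orderable group of type $F$ with solvable word problem embed in a left-orderable simple group of type $F$?
\end{question}

\subsection*{Outline}
In \S\ref{sec:cycles} we describe the two splittings of $\Gamma$ and give conditions for it to be of type $F$ and left-orderable. Theorem~\ref{thm:C} is proved in \S\ref{sec:normal}. In \S\ref{sec:family} we define our examples and check \ref{S1}--\ref{S4} for them. Finally, in \S\ref{sec:simplicity} we show that they are simple and deduce Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Cycles of actions}\label{sec:cycles}

Throughout this section, $\Gamma$ is the group associated to a cycle of actions $(G_i,\rho_i)$. We use basic Bass--Serre theory \cite{Serre} freely.

\subsection{Two splittings}
For $i\in\bbZ/4$, set
\[
H_i:=(G_i\rtimes G_{i-1})*_{G_i}(G_{i+1}\rtimes G_i),\qquad C_i:=G_{i-1}*G_{i+1}.
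\]
Note that $C_i=C_{i+2}$. Let $Q_i$ be the kernel of the retraction $C_i\to G_{i-1}$ that kills $G_{i+1}$. It is the free product of the conjugates $\omega G_{i+1}\omega\ii$, for $\omega\in G_{i-1}$.

\begin{lemma}\label{lem:structure}
The following hold.
\begin{enumerate}
\item $H_i=Q_i\rtimes(G_i\rtimes G_{i-1})$. In particular, $C_i=Q_i\rtimes G_{i-1}$ embeds in $H_i$, and $G_i$ is both a left and a right transversal for it.
\item $\Gamma=H_0*_{C_0}H_2=H_1*_{C_1}H_3$.
\item $C_0\cap C_1=1$ in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_{i-1}$ act on $Q_i$ by conjugation, and let $g\in G_i$ act on the free factors of $Q_i$ by
\begin{equation}\label{eq:action}
\omega h\omega\ii\longmapsto \omega\,\rho_i(\omega\ii g\omega)(h)\,\omega\ii\qquad(\omega\in G_{i-1},\ h\in G_{i+1}).
\end{equation}
Conjugating this automorphism by $\omega_0\in G_{i-1}$ replaces $g$ by $\omega_0g\omega_0\ii$, so we obtain an action of $G_i\rtimes G_{i-1}$ on $Q_i$. The defining relations of $H_i$ hold in the resulting semidirect product. Conversely, \eqref{eq:action} is conjugation by $g$ in $H_i$. Hence the identity maps of $G_{i-1}$, $G_i$ and $G_{i+1}$ induce mutually inverse homomorphisms between the two groups, proving (1).

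Part (2) follows by comparing presentations. For (3), a non-trivial element of $C_1=G_0*G_2$ is an alternating product of elements of $H_0\setminus C_0$ and $H_2\setminus C_0$. By the normal form theorem for amalgams, it does not lie in $C_0$.
\end{proof}

\begin{proposition}\label{prop:typeF}
Suppose that each $G_i$ has a finite classifying space of dimension $d_i\ge1$ and Euler characteristic $\chi_i$. Then $\Gamma$ has a finite classifying space of dimension at most $\max_i(d_i+d_{i+1})$, and
\[
\chi(\Gamma)=(\chi_0+\chi_2-1)(\chi_1+\chi_3-1).
\]
\end{proposition}

\begin{proof}
The extension $G_{i+1}\rtimes G_i$ has a classifying space with one $(j+k)$-cell for each pair consisting of a $j$-cell for $G_i$ and a $k$-cell for $G_{i+1}$; see \cite[\S7.1]{Geoghegan}. Classifying spaces for $H_i$, and then for $\Gamma$, are obtained as double mapping cylinders over classifying spaces of $G_i$ and $C_0$. The cylinders have dimension at most $1+\max_i d_i$, which gives the first claim.

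Next, $\chi(C_i)=\chi_{i-1}+\chi_{i+1}-1$ and $\chi(H_i)=\chi_i\,\chi(C_i)$. Substituting into $\chi(\Gamma)=\chi(H_0)+\chi(H_2)-\chi(C_0)$ gives the formula.
\end{proof}

\subsection{Local actions}\label{sec:local}
Let $T_0$ and $T_1$ be the Bass--Serre trees of the splittings of $\Gamma$ over $C_0$ and $C_1$. By Lemma~\ref{lem:structure}, the set $H_i/C_i$ of edges at the vertex stabilized by $H_i$ is identified with $G_i$, the base edge corresponding to $1$. The subgroup $G_i$ acts on this set by left translations. The subgroup $C_i$ acts through the surjection
\[
\pi_i\colon C_i\longrightarrow G_{i-1}\xrightarrow{\ \rho_{i-1}\ }L_i .
\]
Thus $K_i:=\ker\pi_i$ is the kernel of the action of $H_i$ on these edges, and $C_i/K_i\cong L_i$.

For an arbitrary vertex $v$ of either tree, let $\Gamma_v$ be its stabilizer and let $K_v\trianglelefteq\Gamma_v$ be the subgroup fixing all edges at $v$. If $\varepsilon=vv'$ is an edge, then $K_v$ and $K_{v'}$ are normal subgroups of its stabilizer $\Gamma_\varepsilon$. In particular, they normalize each other.

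\subsection{Orders}
The next proposition is a case of the results of Antol\'in--Dicks--\v Suni\'c on relatively convex subgroups \cite{ADS}. We include a proof, which uses the sign count of Dicks--\v Suni\'c \cite{DS}.

\begin{proposition}\label{prop:order}
Suppose that $C_1$ is left-orderable, and that $L_i$ preserves a left order on $G_i$ for $i=1,3$. Then $\Gamma$ is left-orderable.
\end{proposition}

\begin{proof}
By \S\ref{sec:local}, the edges at each vertex of $T_1$ can be totally ordered in a $\Gamma$-equivariant way. Also fix a $\Gamma$-invariant orientation of the edges.

Given distinct edges $\varepsilon,\varepsilon'$, let $\varepsilon=\varepsilon_0,\dots,\varepsilon_s=\varepsilon'$ be the edges met by the geodesic between their midpoints. Give the turn $(\varepsilon_{j-1},\varepsilon_j)$ the sign $+1$ if $\varepsilon_{j-1}<\varepsilon_j$ at their common vertex, and $-1$ otherwise. Give each of $\varepsilon_1,\dots,\varepsilon_{s-1}$ the sign $+1$ if it is traversed along its orientation, and $-1$ otherwise. Let $\sigma(\varepsilon,\varepsilon')$ be the sum of these $2s-1$ signs. Then $\sigma$ is odd-valued, antisymmetric and $\Gamma$-invariant.

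For three distinct edges we have
\[
\sigma(\varepsilon,\varepsilon')+\sigma(\varepsilon',\varepsilon'')+\sigma(\varepsilon'',\varepsilon)=\pm1 .
\]
Indeed, if the midpoints lie on one geodesic, everything cancels except the sign of the middle edge. Otherwise they span a tripod, and everything cancels except three turns at its center. Those three cannot have the same sign, since the order at the center is transitive.

It follows that declaring $\varepsilon\prec\varepsilon'$ when $\sigma(\varepsilon,\varepsilon')>0$ defines a $\Gamma$-invariant total order on the edge set $\Gamma/C_1$. Comparing cosets first, and using a left order on $C_1$ within each coset, gives a left order on $\Gamma$.
\end{proof}

\section{Normal subgroups}\label{sec:normal}

In this section we prove Theorem~\ref{thm:C}, and we assume \ref{S1}--\ref{S4} throughout. We begin with an elementary observation.

\begin{lemma}\label{lem:agree}
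Let $\pi,\pi'\colon K\to L$ be homomorphisms that agree on a subnormal subgroup $M$ of $K$. If $\pi(M)$ has trivial centralizer in $L$, then $\pi=\pi'$.
\end{lemma}

\begin{proof}
If $k\in K$ normalizes $M$, then $\pi(k)$ and $\pi'(k)$ induce the same conjugation on $\pi(M)$, so they are equal. Now proceed up a subnormal series from $M$ to $K$.
\end{proof}

\subsection{Independence along geodesics}
Let $T$ be either $T_0$ or $T_1$.

\begin{lemma}\label{lem:local}
Let $vv'$ be an edge of $T$ and let $f\in\Gamma_v$. If $fkf\ii k\ii\in K_{v'}$ for all $k\in K_v$, then $f$ fixes the edge $vv'$.
\end{lemma}

\begin{proof}
After conjugating, we have $\Gamma_v=H_i$ and $\Gamma_{v'}=H_{i+2}$. The hypothesis then says that $\pi_{i+2}(fkf\ii)=\pi_{i+2}(k)$ for all $k\in K_i$. Write $f=cg$ with $c\in C_i$ and $g\in G_i$. We must show that $g=1$.

Take $k=\omega h\omega\ii$, with $\omega\in G_{i-1}$ and $h\in G_{i+1}$. The map $\pi_{i+2}$ kills $G_{i-1}$ and restricts to $\rho_{i+1}$ on $G_{i+1}$. So \eqref{eq:action} gives
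\[
\rho_{i+1}\big(\rho_i(\omega\ii g\omega)(h)\big)=\pi_{i+2}(c)\ii\,\rho_{i+1}(h)\,\pi_{i+2}(c).
\]
Hence the homomorphism $\rho_{i+1}\circ\rho_i(\ell(g))$ does not depend on $\ell\in L_i$.

If $g\ne1$, then by \ref{S2} there is $\ell_0\in L_i$ such that $g':=\ell_0(g)g\ii\neq1$. For every $\ell\in L_i$ we get
\[
\rho_{i+1}\circ\rho_i(\ell(g'))=\rho_{i+1}\circ\rho_i(\ell\ell_0(g))\circ\rho_i(\ell(g))\ii=\rho_{i+1},
\]
contradicting \ref{S3}.
\end{proof}

\begin{proposition}\label{prop:independence}
If $v_1,\dots,v_s$ are the consecutive vertices of a geodesic in $T$, with $s\ge2$, then
\[
K_{v_1}\cap\dots\cap K_{v_{s-1}}\not\le K_{v_s}.
\]
\end{proposition}

\begin{proof}
We use induction on $s$. The case $s=2$ holds because $G_{i+1}\le K_i$, whereas $\pi_{i+2}(G_{i+1})=L_{i+2}\ne1$.

Let $s\ge3$. Write $\varepsilon_j=v_jv_{j+1}$ and $K[a,b]=K_{v_a}\cap\dots\cap K_{v_b}$. For $a<b$, the group $K[a,b]$ is normal in $K[a+1,b]$, because $K_{v_{a+1}}$ normalizes $K_{v_a}$. Therefore, for $a\le b<s$,
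\begin{equation}\label{eq:subnormal}
K[a,b]\ \text{ is subnormal in }K_{v_b}\text{ and in }\Gamma_{\varepsilon_b}.
\end{equation}
Suppose for a contradiction that $K[1,s-1]\le K_{v_s}$. Set
\[
A:=K[1,s-2],\qquad M:=K[2,s-1].
\]

We claim that every $f\in A$ fixes $\varepsilon_{s-1}$. Let $k\in M$ and consider the commutator $fkf\ii k\ii$.
\begin{itemize}
\item It lies in $K_{v_j}$ for $2\le j\le s-2$, since both $f$ and $k$ do.
\item It lies in $K_{v_1}$, since $f\in K_{v_1}$ and $k\in K_{v_2}$ normalizes $K_{v_1}$.
\item It lies in $K_{v_{s-1}}$, since $k\in K_{v_{s-1}}$ and $f\in K_{v_{s-2}}$ normalizes $K_{v_{s-1}}$.
\end{itemize}
By our supposition, it therefore lies in $K_{v_s}$. Let $\pi\colon\Gamma_{\varepsilon_{s-1}}\to\Gamma_{\varepsilon_{s-1}}/K_{v_s}$ be the quotient map. We have shown that the homomorphisms $k\mapsto\pi(k)$ and $k\mapsto\pi(fkf\ii)$, both defined on $K_{v_{s-1}}$, agree on $M$.

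By the induction hypothesis for $v_2,\dots,v_s$ and by \eqref{eq:subnormal}, $\pi(M)$ is a non-trivial subnormal subgroup of $\Gamma_{\varepsilon_{s-1}}/K_{v_s}$. This quotient is isomorphic to some $L_i$, so $\pi(M)$ has trivial centralizer by \ref{S1}. By Lemma~\ref{lem:agree}, the two homomorphisms agree on all of $K_{v_{s-1}}$. The claim now follows from Lemma~\ref{lem:local}.

On the other hand, by the induction hypothesis for $v_1,\dots,v_{s-1}$ and by \eqref{eq:subnormal}, the image of $A$ in $\Gamma_{\varepsilon_{s-2}}/K_{v_{s-1}}$ is non-trivial and subnormal. By \S\ref{sec:local}, this quotient acts on the edges at $v_{s-1}$ as some $L_j$ acts on $G_j$, with $\varepsilon_{s-2}$ corresponding to $1$. As $\varepsilon_{s-1}\ne\varepsilon_{s-2}$, the claim contradicts \ref{S2}.
\end{proof}

\subsection{From edge groups to the groups $G_i$}

\begin{lemma}\label{lem:edge}
Every non-trivial normal subgroup $N$ of $\Gamma$ meets both $C_0$ and $C_1$ non-trivially. Moreover, $\Gamma$ acts faithfully on $T_0$.
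\end{lemma}

\begin{proof}
Suppose that $N\cap C_i=1$ for some $i\in\{0,1\}$, so that $N$ acts freely on the edges of $T_i$. Then $N$ contains a hyperbolic element. Indeed, a non-trivial elliptic element of $N$ fixes exactly one vertex, a suitable conjugate of it fixes a different vertex, and the product of the two is hyperbolic.

Let $g\in N$ be hyperbolic, with axis $(v_j)_{j\in\bbZ}$ and $gv_j=v_{j+s}$, where $s\ge1$. Put $S=K_{v_1}\cap\dots\cap K_{v_{s+1}}$. Each $f\in S$ fixes the edges $\varepsilon=v_1v_2$ and $g\varepsilon$. So $f\ii g\ii fg\in N$ fixes $\varepsilon$ and is trivial. Hence $g$ centralizes $S$, and
\[
S=gSg\ii=K_{v_{s+1}}\cap\dots\cap K_{v_{2s+1}}\le K_{v_{s+2}}.
\]
This contradicts Proposition~\ref{prop:independence} and proves the first statement.

The kernel of the action on $T_0$ is a normal subgroup contained in $C_0$. It meets $C_1$ trivially by Lemma~\ref{lem:structure}(3), so it is trivial.
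\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $N$ be a non-trivial normal subgroup of $\Gamma$. By Lemma~\ref{lem:edge}, some $w\in N$ fixes one edge of $T_0$ and moves another. We can choose these two edges to be adjacent. After conjugating, we thus have $w\in N\cap C_i$ and $\pi_i(w)\ne1$, for some $i\in\{0,2\}$.

Write $w=x\omega$ with $x\in Q_i$ and $\omega\in G_{i-1}$, so that $\rho_{i-1}(\omega)\neq1$. The element $x$ lies in the subgroup generated by finitely many conjugates $\omega_jG_{i+1}\omega_j\ii$, with $\omega_j\in G_{i-1}$. It therefore commutes with
\[
Z:=\bigcap_j\omega_j(\ker\rho_i)\omega_j\ii .
\]
By \ref{S4}, this is a finite intersection of non-trivial normal subgroups of $G_i$. Normal subgroups with trivial intersection commute, so $Z\ne1$ by \ref{S1}. By Lemma~\ref{lem:agree}, the non-trivial automorphism $\rho_{i-1}(\omega)$ of $G_i$ moves some $z\in Z$. Then
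\[
w\ii zwz\ii=\omega\ii z\omega z\ii
\]
is a non-trivial element of $N\cap G_i$.

Finally, suppose that $N\cap G_j\ne1$ for some $j$. This subgroup is $L_j$-invariant, so by \ref{S3} it contains an element $g$ with $\rho_j(g)\ne1$. For a suitable $h\in G_{j+1}$, the commutator $ghg\ii h\ii$ is then a non-trivial element of $N\cap G_{j+1}$. Going around the cycle completes the proof.
\end{proof}

\section{A family of cycles}\label{sec:family}

Our examples depend on a finite simplicial graph $\Delta$, an integer $m\in\{0,2,3,\dots\}$ and a large enough integer $n\ge7$. When $\Delta$ is empty, every $n\ge 7$ is allowed. The basic case is $\Delta=\emptyset$ and $m=0$. There the groups $J$ and $D$ below are trivial, and all four $G_i$ are free.

\subsection{The groups}
Let $J$ be the right-angled Artin group with two generators $a_\xi,b_\xi$ for each vertex $\xi$ of $\Delta$, in which generators with adjacent indices commute. It retracts onto the right-angled Artin group of $\Delta$. Writing $F(\cdot)$ for the free group on a given basis, set
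\begin{align*}
Y_0&=F(a_1,b_1,a_2,b_2), & U&=F(a_3,b_3,\dots,a_7,b_7), & B&=F(w_1,\dots,w_n),\\
Y&=Y_0*J, & W&=U*B, & D&=\bbZ^m .
\end{align*}
We abbreviate $p=a_7$ and $q=b_7$. The two groups that make up our cycle are the right-angled Artin groups
\[
E:=Y*U\qquad\text{and}\qquad R:=E*B*D=Y*W*D.
\]

Let $\tau\in\Aut(E)$ act on each pair of generators $(a,b)$ with the same index by
\[
a\mapsto ab,\qquad b\mapsto bab .
\]
On the abelianization, $\tau$ is block diagonal with all blocks equal to
$X=\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$. The eigenvalues of $X$ are $(3\pm\sqrt5)/2$, and $\det(X-I)=-1$.

Let $P:=Y\rtimes\gen t$, where $t$ has infinite order and $tyt\ii=\tau(y)$. We let $P$ act on $E$ and on $R$ as follows:
\begin{itemize}
\item in both cases, $y\in Y$ acts by conjugation;
\item on $E$, the element $t$ acts as $\tau$;
\item on $R$, the element $t$ acts as $\tau$ on $Y$ and as the identity on $W*D$.
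\end{itemize}
Denote the automorphisms defined by $x\in P$ by $x_E$ and $x_R$. They preserve $Y$ and have the same restriction to it. This action of $P$ on $Y$ is faithful, because $X$ has infinite order and $Y$ has trivial center.

For $j\ge1$, put $c_j:=a_1^ja_2^j\in Y_0$. Let $\gen\delta$ be an infinite cyclic group. Define a homomorphism
\[
\psi\colon E*\gen\delta\to P
\]
by sending $p\mapsto t$ and $q\mapsto c_1$, the twelve generators $a_1,b_1,\dots,a_6,b_6$ to $c_2,\dots,c_{13}$, the element $\delta$ to $c_{14}$, and each $x\in J$ to $c_{15}xc_{15}\ii$.

\begin{lemma}\label{lem:psi}
The homomorphism $\psi$ is injective.
\end{lemma}

\begin{proof}
We first show that the elements $\tau^k(c_j)=\tau^k(a_1^j)\,\tau^k(a_2^j)$, for $k\in\bbZ$ and $j\ge1$, freely generate a free group. The vectors $jX^k\binom10$ are non-zero and pairwise distinct: $j$ is the greatest common divisor of the coordinates, and no eigenvalue of $X$ is a root of unity. So the $\tau^k(a_1^j)$ are distinct non-trivial elements of $F(a_1,b_1)$, and likewise for the $\tau^k(a_2^j)$ in $F(a_2,b_2)$.

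Expand a non-empty reduced word in the $\tau^k(c_j)$ in the free product $F(a_1,b_1)*F(a_2,b_2)$. Each letter contributes one syllable from each factor. Two neighboring syllables lie in the same factor only where the exponent changes sign, and there they merge into a single non-trivial syllable. Thus the word is non-trivial.

Now let $V$ be generated by the $\tau^k(c_j)$ with $j\le14$, and $V'$ by the $\tau^k(c_{15})$. Then $V*V'*J$ embeds in $Y$. Inside it, $V$ and the conjugates $\tau^k(c_{15})J\tau^k(c_{15})\ii$ generate their free product, as one sees in the kernel of the retraction onto $V'$.

An element of $\ker\psi$ has exponent sum zero in $p$. The subgroup of all elements with this exponent sum zero is the free product of the conjugates of $F(a_1,b_1,\dots,a_6,b_6,q,\delta)*J$ by the powers of $p$. By the previous paragraph, $\psi$ is injective on this subgroup.
\end{proof}

\subsection{The actions}
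Let $\lambda\colon R\to E*\gen\delta$ be the identity on $E$, trivial on $B$, and given on $D$ by $(x_1,\dots,x_m)\mapsto\delta^{x_1}$. Put $\varphi:=\psi\circ\lambda\colon R\to P$, and define
\[
\rho\colon R\to\Aut(E),\qquad \rho(g):=\varphi(g)_E .
\]

For the action in the other direction, let
\[
\calA:=\Aut(W)\times\GL_m(\bbZ)
\]
act on $R=Y*W*D$, fixing $Y$ pointwise. This action commutes with that of $P$. By Nielsen's theorem, the automorphism group of a finitely generated free group is generated by four elements and maps onto the automorphism group of the abelianization \cite[\S3.5]{MKS}. So $\calA$ is generated by eight elements.

We define $\alpha\colon E\to\calA$ by sending $a_3,b_3,\dots,a_6,b_6$ to generators of $\calA$, sending $p$ and $q$ to the identity, and mapping $Y$ into $\Aut(B)\le\Aut(W)$ as follows. Let $\eta\colon Y\to\bbZ$ be the exponent sum in $a_1$, so that $\eta(c_1)=1$. An element $y\in Y$ preserves each of four free factors of $B$.
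\begin{itemize}
\item On $F(w_1,w_2)$, it acts through the retraction $Y\to Y_0$, followed by a lift to $\Aut(F(w_1,w_2))$ of an embedding $Y_0\to\GL_2(\bbZ)$.
\item On $F(w_3,w_4)$, it acts as $\mu^{\eta(y)}$, where $\mu(w_3)=w_3w_4$ and $\mu(w_4)=w_4w_3w_4$.
\item On $F(w_5,w_6,w_7)$, it acts as $\nu^{\eta(y)}$, where $\nu(w_5)=w_5$, $\nu(w_6)=w_6w_5$ and $\nu(w_7)=w_7w_6$.
\item On $F(w_8,\dots,w_n)$, it acts trivially if $\Delta=\emptyset$, and through a faithful action of $Y$ otherwise.
\end{itemize}
The last item is possible for all large $n$. Indeed, every finitely generated right-angled Artin group embeds in a pure braid group \cite{KK}, and Artin's action of a braid group on a free group is faithful.

Let $\bar\alpha\colon Y\to\GL_n(\bbZ)$ be the induced action on the abelianization of $B$. By construction,
\begin{equation}\label{eq:faithful}
\alpha\text{ is injective on }Y,\qquad \bar\alpha\text{ is injective on }Y_0 .
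\end{equation}
Now define
\[
\theta\colon E\to\Aut(R),\qquad\theta(e):=\psi(e)_R\circ\alpha(e).
\]
This is a homomorphism, since the actions of $P$ and $\calA$ commute. By Lemma~\ref{lem:psi}, $\theta(e)$ acts non-trivially on $Y$ whenever $e\neq1$, so $\theta$ is injective. Since $\psi$ maps $a_3,b_3,\dots,a_6,b_6$ into $Y$, we also have:
\begin{equation}\label{eq:allbeta}
\text{for every }\beta\in\calA\text{ there is }y\in Y\text{ with }y_R\circ\beta\in\theta(E).
\end{equation}

\begin{definition}\label{def:example}
Let $\Gamma(\Delta,m,n)$ be the group associated to the cycle of actions in which $G_0,G_2$ are copies of $R$, the groups $G_1,G_3$ are copies of $E$, and
\[
\rho_0=\rho_2=\rho,\qquad\rho_1=\rho_3=\theta .
\]
\end{definition}

\subsection{Orderability}
The order on $E$ in the next proof is constructed as in Perron--Rolfsen \cite{PR}.

\begin{proposition}\label{prop:LO}
The group $\Gamma(\Delta,m,n)$ is left-orderable.
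\end{proposition}

\begin{proof}
The lower central series of a finitely generated right-angled Artin group has trivial intersection and free abelian quotients of finite rank \cite{DK}. In particular, $C_1=R*R$ is left-orderable.

Let $(\gamma_k)$ be the lower central series of $E$. The space $(\gamma_k/\gamma_{k+1})\otimes\bbR$ is a $\tau$-equivariant quotient of $H_1(E;\bbR)^{\otimes k}$. So it has a basis of eigenvectors of $\tau$ with positive eigenvalues. Order it lexicographically in this basis, and call $g\in\gamma_k\setminus\gamma_{k+1}$ positive if its image is positive. This defines a left order on $E$ that is preserved by $\tau$ and by all inner automorphisms, hence by $\rho(R)$. Proposition~\ref{prop:order} now applies.
\end{proof}

\subsection{The conditions of Theorem~\ref{thm:C}}

\begin{proposition}\label{prop:conditions}
The cycle in Definition~\ref{def:example} satisfies \ref{S1}--\ref{S4}.
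\end{proposition}

The proof needs two standard facts, which we prove in the form in which they are used. The second is a version of Baumslag's big powers argument \cite{Baumslag}.

\begin{lemma}\label{lem:freeproduct}
Let $G$ be a free product of two torsion-free groups, and let $H\le G$ be non-abelian and not conjugate into a factor. Then every non-trivial subnormal subgroup $M$ of $H$ has trivial centralizer in $G$.
\end{lemma}

\begin{proof}
The group $G$ acts on its Bass--Serre tree with trivial edge stabilizers. If $z\ne1$ centralizes $M$, then $M$ lies in the stabilizer $S$ of the unique fixed vertex of $z$ or of the axis of $z$. Thus $S$ is a conjugate of a factor or, as $G$ is torsion-free, is infinite cyclic. In both cases $S$ is malnormal, so it contains the normalizer of each of its non-trivial subgroups. Going up a subnormal series gives $H\le S$, a contradiction.
\end{proof}

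\begin{lemma}\label{lem:separate}
For every $1\neq g\in R$ there is $\beta\in\calA$ with $\varphi(\beta(g))\ne1$. If $g\in B$, then $\beta$ can be chosen so that, in addition, $\varphi(\beta(g))\in Y_0$.
\end{lemma}

\begin{proof}
Write $a=a_3$ and $b=b_3$. For $k\ge1$, let $\beta_k\in\Aut(W)$ fix $U$ and send $w_j\mapsto w_ja^{jk}ba^{jk}$ for all $j$. We claim that if $1\ne u\in W$, then $\lambda\beta_k(u)\ne1$ for all large $k$.

This is clear if $u\in U$. Otherwise, write $u=u_0w_{j_1}^{e_1}u_1\cdots w_{j_s}^{e_s}u_s$ in reduced form, with $s\ge1$, $u_r\in U$ and $e_r=\pm1$. Then
\[
\lambda\beta_k(u)=(u_0a^{e_1j_1k})\,b^{e_1}z_1b^{e_2}\cdots z_{s-1}b^{e_s}\,(a^{e_sj_sk}u_s),
\]
where $z_r=a^{e_rj_rk}u_ra^{e_{r+1}j_{r+1}k}$. Let $k$ exceed the length of every $u_r$. Then $z_r=1$ would force $u_r=1$ and $e_rj_r=-e_{r+1}j_{r+1}$, which is excluded. The reduced form of each $z_r$ therefore begins and ends with $a^{\pm1}$. Similarly, the first bracket ends with $a^{\pm1}$ and the last begins with $a^{\pm1}$. So none of the displayed letters $b^{e_r}$ cancels, proving the claim.

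Now write $g$ in normal form in $Y*W*D$. Choose $k$ such that $\lambda\beta_k$ kills none of its $W$-syllables. Choose an element of $\GL_m(\bbZ)$ whose first row is orthogonal to none of its $D$-syllables. Together these give $\beta\in\calA$ such that $\lambda\beta$ maps the normal form of $g$ to a normal form in $Y*U*\gen\delta$. Thus $\varphi(\beta(g))\neq1$ by Lemma~\ref{lem:psi}. If $g\in B$, then $\varphi(\beta(g))\in\psi(\gen{a,b})\le Y_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conditions}]
Each $G_i$ and each $L_i$ is isomorphic to $R$, $E$ or $E*\gen\delta$. So \ref{S1} follows from Lemma~\ref{lem:freeproduct}. Condition \ref{S4} holds because $\rho(B)=1$.

We next check \ref{S2}. Write $G_i=Y*Z$, where $Z=U$ for odd $i$ and $Z=W*D$ for even $i$. Restricting automorphisms to $Y$ identifies $L_i$ with a subgroup of $P$ containing $\psi(E)$. Under this identification, an element $y\in L_i\cap Y$ acts on $G_i$ as $g\mapsto y\beta(g)y\ii$, for some automorphism $\beta$ that fixes $Y$ pointwise and preserves $Z$.

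Suppose that a non-trivial subnormal subgroup $M$ of $L_i$ fixes $g\in G_i$. By \ref{S1}, $M$ is non-abelian, so $M'=[M,M]$ is a non-trivial subnormal subgroup of $L_i\cap Y$. If $g\notin Y$, write $g=y_0z_1y_1\cdots z_sy_s$ with $s\ge1$, where all $z_j\in Z$ and $y_1,\dots,y_{s-1}\in Y$ are non-trivial and $y_0,y_s\in Y$. An element $1\ne y\in M'$ sends $g$ to
\[
(yy_0)\,\beta(z_1)\,y_1\cdots\beta(z_s)\,(y_sy\ii),
\]
which differs from $g$ by uniqueness of normal forms. Hence $g\in Y$, and $g$ centralizes $M'$. The group $L_i\cap Y$ contains $c_1$ and $c_2$. It is therefore non-abelian and not conjugate into a factor of $Y=F(a_1,b_1)*\big(F(a_2,b_2)*J\big)$. Lemma~\ref{lem:freeproduct} gives $g=1$.

It remains to check \ref{S3}. If $1\ne g\in E$, then $\theta(g)$ preserves $Y$ and acts non-trivially on it. As $\rho$ is injective on $Y$, we get $\rho\circ\theta(g)\ne\rho$. If $1\ne g\in R$, then Lemma~\ref{lem:separate} and \eqref{eq:allbeta} provide $\ell\in\theta(E)$ with $\rho(\ell(g))\ne1$. As $\theta$ is injective, we get $\theta\circ\rho(\ell(g))\ne\theta$.
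\end{proof}

\section{Simplicity}\label{sec:simplicity}

In this section we prove the following result and then deduce Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{theorem}\label{thm:simple}
The group $\Gamma=\Gamma(\Delta,m,n)$ is simple.
\end{theorem}

Fix a non-trivial normal subgroup $N$ of $\Gamma$, and regard $N_i:=N\cap G_i$ as a normal subgroup of $R$ or of $E$. By Theorem~\ref{thm:C} and Proposition~\ref{prop:conditions}, each $N_i$ is non-trivial. The relations \eqref{eq:Gamma} show that $N_i$ is $L_i$-invariant, and that
\begin{equation}\label{eq:relay}
\rho_i(g)(h)\equiv h \pmod{N_{i+1}}\qquad\text{for all }g\in N_i,\ h\in G_{i+1}.
\end{equation}
By \eqref{eq:allbeta}, the subgroups $N_0$ and $N_2$ of $R$ are $\calA$-invariant. For $i\in\{0,2\}$, set $M_i:=\varphi(N_i)\le P$.

The next lemma carries information from one copy of $R$ to the other.

\begin{lemma}\label{lem:transfer}
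Let $i\in\{0,2\}$ and $y\in M_i\cap Y$. Then:
\begin{enumerate}
\item $\alpha(y)(u)\,u\ii\in N_{i+2}$ for every $u\in B$;
\item $c_1^{\,k}\in M_{i+2}$ for every entry $k$ of the matrix $\bar\alpha(y)-I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\in B$, let $\kappa_u\in\Aut(W)$ send $p\mapsto pu$ and fix the other basis elements. The map $u\mapsto\kappa_u$ is a homomorphism, and $\alpha(y)\kappa_u\alpha(y)\ii=\kappa_{\alpha(y)(u)}$.

Fix $u\in B$ and put $u'=\alpha(y)(u)u\ii$. Choose $e\in E$ with $\alpha(e)=\kappa_u$. Some element of $N_i$ acts on $E$ as conjugation by $y$, so $e':=yey\ii e\ii$ lies in $N_{i+1}$ by \eqref{eq:relay}. We have $\alpha(e')=\kappa_{u'}$. Also $z:=\psi(e')$ is a commutator in $P$, and so lies in $Y$. Thus $\theta(e')=z_R\circ\kappa_{u'}$, and a second application of \eqref{eq:relay} gives
\[
zqz\ii\equiv q\qquad\text{and}\qquad zpu'z\ii\equiv p\pmod{N_{i+2}}.
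\]
The element of $\calA$ that exchanges $p$ and $q$ preserves $N_{i+2}$ and fixes $z$. Applying it to the first congruence gives $zpz\ii\equiv p$. The second congruence then gives $u'\in N_{i+2}$, proving (1).

An entry $k$ of $\bar\alpha(y)-I$ is the exponent sum of some $w_l$ in some $u'=\alpha(y)(w_j)w_j\ii$. Let $\beta\in\Aut(W)$ send $w_l\mapsto w_lq$ and fix the other basis elements. Then $\beta(u')\in N_{i+2}$ by (1), and $\varphi(\beta(u'))=\psi(q^k)=c_1^{\,k}$.
\end{proof}

\begin{lemma}\label{lem:power}
For $i\in\{0,2\}$, the group $M_i$ contains a non-trivial power of $c_1$.
\end{lemma}

\begin{proof}
Each step below is carried out for both values of $i$.

By Lemma~\ref{lem:separate}, $M_i$ is a non-trivial normal subgroup of the strongly centerless group $\varphi(R)$. So it is non-abelian, and $1\ne[M_i,M_i]\le M_i\cap Y$. Since $\alpha$ is injective on $Y$ by \eqref{eq:faithful}, Lemma~\ref{lem:transfer}(1) shows that $N_0\cap B$ and $N_2\cap B$ are non-trivial.

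The second statement of Lemma~\ref{lem:separate} now gives $M_i\cap Y_0\ne1$. Since $\bar\alpha$ is injective on $Y_0$, the result follows from Lemma~\ref{lem:transfer}(2).
\end{proof}

To remove the power, we use the least prime divisor argument of Higman \cite{Higman}. The prime $2$ is treated separately, by means of $\nu$.

\begin{lemma}\label{lem:one}
For $i\in\{0,2\}$, we have $c_1\in M_i$.
\end{lemma}

\begin{proof}
Let $k_i\ge1$ generate the subgroup $\{j\in\bbZ\mid c_1^{\,j}\in M_i\}$, which is non-zero by Lemma~\ref{lem:power}. By Lemma~\ref{lem:transfer}(2), $\bar\alpha(c_1)^{k_i}\equiv I\pmod{k_{i+2}}$. So the least common multiple $k$ of $k_0$ and $k_2$ satisfies
\[
\bar\alpha(c_1)^k\equiv I\pmod k .
\]
The exponent sum of $w_5$ in $\nu^k(w_7)$ is $\binom k2$. Hence $k$ divides $\binom k2$, which means that $k$ is odd. The block corresponding to $\mu$ gives $X^k\equiv I\pmod k$.

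Suppose that $k>1$, and let $r$ be its least prime divisor. The order of $X$ modulo $r$ divides both $k$ and $|\SL_2(\bbZ/r)|=r(r-1)(r+1)$. As $r$ is odd, all prime divisors of $(r-1)(r+1)$ are smaller than $r$. The order therefore divides $r$, and
\[
(X-I)^r\equiv X^r-I\equiv0\pmod r .
\]
This contradicts $\det(X-I)=-1$. Hence $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $i\in\{0,2\}$. By Lemmas~\ref{lem:one} and~\ref{lem:transfer}(1), $N_i$ contains $\nu(w_6)w_6\ii=w_6w_5w_6\ii$. Being $\calA$-invariant, it contains all of $W$, and in particular $p$.

Since $\rho(p)=\tau$, it follows from \eqref{eq:relay} that $ab\equiv a$ and $bab\equiv b$ modulo $N_{i+1}$, for every pair $(a,b)$ of generators of $E$ with the same index. These congruences force $a,b\in N_{i+1}$. Thus $N_1=E$ and $N_3=E$.

By \eqref{eq:relay}, $\theta(E)$ now acts trivially on $R/N_i$. As $\theta(p)$ acts on $Y$ as $\tau$, the same computation gives $Y\le N_i$. By \eqref{eq:allbeta}, it follows that $\calA$ acts trivially on $R/N_i$. If $m\ge2$, applying elementary matrices gives $D\le N_i$; if $m=0$, then $D$ is trivial. So $N$ contains all four groups $G_j$, and $N=\Gamma$.
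\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $\Delta=\emptyset$. Let $m=0$ if $d=2$, and $m=d-1$ if $d\ge3$. For each $n\ge7$, the group $\Gamma=\Gamma(\emptyset,m,n)$ is left-orderable by Proposition~\ref{prop:LO} and simple by Theorem~\ref{thm:simple}.

The group $E$ is free of rank $14$, and $R$ has a finite classifying space of dimension $d-1$. By Proposition~\ref{prop:typeF}, $\Gamma$ has a finite classifying space of dimension at most $d$. On the other hand, $G_1\rtimes G_0\le\Gamma$ contains $\bbZ^d$. Indeed, $c_{14}\in G_1$ commutes with $w_1\in G_0$, which settles the case $d=2$, and with $D\le G_0$, which settles the case $d\ge3$. So the cohomological dimension of $\Gamma$ is exactly $d$.

Finally, Proposition~\ref{prop:typeF} gives $\chi(\Gamma)=27(2n+27)$ if $d=2$, and $\chi(\Gamma)=27(2n+29)$ if $d\ge3$. Different values of $n$ therefore give non-isomorphic groups.
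\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Given a finite graph $\Delta$, let $n$ be large enough for $\Gamma(\Delta,0,n)$ to be defined. This group contains $J$, and hence the right-angled Artin group of $\Delta$. It is left-orderable by Proposition~\ref{prop:LO} and simple by Theorem~\ref{thm:simple}. The Salvetti complexes of $E$ and $R$ are finite classifying spaces, so $\Gamma(\Delta,0,n)$ is of type $F$ by Proposition~\ref{prop:typeF}.
\end{proof}

\end{document}
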